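\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\sO}{\mathscr O}
\newcommand{\sA}{\mathscr A}
\newcommand{\sC}{\mathscr C}
\newcommand{\sF}{\mathscr F}
\newcommand{\vep}{\varepsilon}
\newcommand{\bs}{\setminus}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Int}{int}

\begin{document}

\subjclass[2020]{32E20, 32E30, 46J10, 46J15}
\title[Local and global approximation]{Local approximation does not imply global approximation on polynomially convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact polynomially convex set $X$ in $\C^2$ is constructed such that $P(X)\neq C(X)$, although $P(E)=C(E)$ for every proper closed subset $E$ of $X$. This gives a negative answer to the localization question for uniform algebras posed at the 1965 Tulane symposium. Counterexamples are also obtained on every compact manifold of dimension at least two, and in dimension at least three they are generated by $C^\infty$ functions. Thus neither the smoothness hypothesis nor the restriction on the dimension can be removed from Izzo's localization theorem for two-manifolds.
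\end{abstract}

\maketitle

\section{Introduction}

Errett Bishop proved that rational approximation in the plane is a local matter: a function on a compact planar set that is a uniform limit of rational functions near each point is such a limit on the whole set (see \cite[Section~II.10]{Gamelin}). Eva Kallin \cite{Kallin} showed that the corresponding statement for an individual function fails in a general uniform algebra. One can still hope for a global conclusion when \emph{every} continuous function is locally approximable. Call a uniform algebra $A$ on a compact space $X$ \emph{locally dense} if each point of $X$ has a closed neighborhood $E$ such that $A|E$ is dense in $C(E)$. The following question was posed in the proceedings of the symposium on function algebras held at Tulane University in 1965 \cite{Birtel}; see also \cite{AI, Izzo-loc}.

\begin{question}\label{tulane}
If $A$ is a locally dense uniform algebra on $X$, and the maximal ideal space of $A$ is $X$, must $A=C(X)$?
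\end{question}

The disc algebra on the circle shows why the hypothesis on the maximal ideal space is made. Alexander Izzo \cite{Izzo-union} has found other locally dense algebras, on arcs and Cantor sets, and these too have larger maximal ideal spaces.

Affirmative answers are known under additional hypotheses. By a theorem of John Rainwater \cite{Rainwater}, $A=C(X)$ if every continuous function is locally \emph{equal} to a member of $A$. Izzo \cite{Izzo-loc} answered Question~\ref{tulane} affirmatively for algebras generated by $C^1$ functions on a compact two-manifold. John Anderson and Izzo \cite{AI} did so for algebras generated by real-analytic functions on suitable compact subsets of real-analytic varieties of any dimension.

We will show that in general the answer is negative, even for polynomial approximation in $\C^2$, and even when approximation is possible on \emph{every} proper closed subset. We will also show that the affirmative results for manifolds depend on their hypotheses. We prove three theorems.

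\begin{theorem}\label{main1}
There exists a compact polynomially convex set $X$ in $\C^2$ such that $P(X)\neq C(X)$ but $P(E)=C(E)$ for every proper closed subset $E$ of $X$.
\end{theorem}

\begin{theorem}\label{main2}
Let $K$ be a compact Hausdorff space in which the suspension of the Cantor set can be embedded. Then $K$ is the maximal ideal space of a locally dense uniform algebra $A\neq C(K)$. Furthermore, it can be arranged that two distinct points of $K$ lie in the same Gleason part for $A$.
\end{theorem}

\begin{theorem}\label{main3}
Every compact smooth manifold $M$ of dimension $m\geq 2$, with or without boundary, is the maximal ideal space of a locally dense uniform algebra $A\neq C(M)$. If $m\geq 3$, then $A$ can be taken to be generated by $C^\infty$ functions. If $m\geq 4$, then $A$ can be taken to be $P(M)$ for a polynomially convex $C^\infty$ embedding of $M$ in some $\C^N$.
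\end{theorem}

By Lavrentiev's theorem, $\C^2$ cannot be replaced by $\C$ in Theorem~\ref{main1}. In the terminology of Kenneth Hoffman and Isadore Singer \cite{HS}, that theorem gives a nontrivial algebra that is \emph{pervasive} on its maximal ideal space. Theorem~\ref{main3} shows that the theorem of \cite{Izzo-loc} fails for continuous generators on surfaces and for smooth generators on three-manifolds. It also shows that real-analyticity cannot be weakened to $C^\infty$ smoothness in \cite{AI}.

Our argument resembles Izzo's proof that no topological condition forces the polynomial and rational hulls of a set to coincide \cite{Izzo}. There a model set is first obtained by lifting to one more complex dimension, using a theorem of Izzo and Norman Levenberg \cite{IL}. The lift destroys an unwanted local feature, namely analytic discs, and retains a global one, namely a nontrivial hull. Approximation on the lift is deduced from approximation on the base by examining the fibers \cite[Theorem~4.7]{Izzo}. The model algebra is then transplanted to every space that contains the model. We use this fiber argument and this transplantation, while our lifts concern a different pair of features. They destroy the obstructions to approximation outside a prescribed small open set, and they retain a lower bound for the distance from $\bar z$ to the polynomials.

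This requires a different lift. We pass to a branched cover all of whose branch points lie in the small open set, and we discard all but a thin piece of each sheet. Away from the branch points the pieces are disjoint, and approximation is easy. On the other hand, when the branch points are numerous, a bounded holomorphic function has nearly the same values on all the sheets, so that the thin pieces together behave like the whole base.

The last effect is the one discovered by Pekka Myrberg \cite{Myrberg} for covers with infinitely many branch points. Normal families on curves of high degree are used in a related way in Brian Cole's counterexample to the corona theorem for Riemann surfaces (see \cite[Chapter~4]{Gamelin2}). Iterated adjunction of roots goes back to Cole \cite{Cole} and, within $\C^2$, to John Wermer \cite{Wermer}. Truncated Riemann surfaces are used by Izzo in \cite{Izzo-Dir}.

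Section~\ref{prelim} lists the standard results we need. The lift is constructed in Section~\ref{lifting} and iterated in Section~\ref{proof1} to prove Theorem~\ref{main1}. Section~\ref{abstract}, which is independent of these two sections, gives a second model algebra. The models are transplanted in Section~\ref{proof23}. Section~\ref{conclusion} concerns maximal subalgebras and some remaining questions.

\section{Preliminaries}\label{prelim}

Our notation for uniform algebras is that of \cite{Gamelin}. In particular, $\|f\|_X$ is the supremum of $|f|$ on $X$. For compact $X\subset\C^N$, the closure of the polynomials in $C(X)$ is $P(X)$, and its maximal ideal space is the polynomial hull $\widehat X$. A uniform algebra $A$ on $X$ is \emph{natural} if its maximal ideal space is $X$. Points $x$ and $y$ lie in the same \emph{Gleason part} if there is a constant $c<2$ with $|f(x)-f(y)|\leq c\|f\|_X$ for all $f\in A$. If this happens with $x\neq y$, then $A\neq C(X)$. We write $D$ for the open unit disc and $(z,w)$ for the coordinates in $\C^2$.

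A compact polynomially convex set $X$ has a basis of compact polynomially convex neighborhoods. By the Oka--Weil theorem, every function holomorphic near such a set belongs to $P(X)$. Lavrentiev's theorem says that $P(X)=C(X)$ for every compact planar set with empty interior and connected complement. Bishop's antisymmetric decomposition says that a continuous function belongs to a uniform algebra $A$ if it is uniformly approximable by $A$ on each maximal set of antisymmetry. See \cite{Gamelin, Stout} for these results. The following is a simple case of the fiber argument in \cite[Theorem~4.7]{Izzo}.

\begin{lemma}\label{fibers}
Let $A$ be a uniform algebra on $Z$. Suppose that $h\in A$ has finite fibers and that $h(Z)$ has empty interior and connected complement. Then $A=C(Z)$.
\end{lemma}

\begin{proof}
Lavrentiev's theorem gives $\bar h\in A$. Hence each set of antisymmetry lies in a fiber of $h$, and being finite, it is a single point. Now apply Bishop's decomposition.
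\end{proof}

An \emph{open Riemann surface} is connected and noncompact. We write $\sO(\Sigma)$ for the algebra of holomorphic functions on a complex manifold $\Sigma$. A compact set $L\subset\Sigma$ is \emph{$\sO(\Sigma)$-convex} if for each $x\in\Sigma\bs L$ some $g\in\sO(\Sigma)$ satisfies $|g(x)|>\|g\|_L$. A compact subset $L$ of an open Riemann surface $\Sigma$ will be called \emph{Runge} if no component of $\Sigma\bs L$ is relatively compact in $\Sigma$. We use the following classical facts about an open Riemann surface $\Sigma$. For the first two see \cite[Chapter~3]{Forster}. The third is due to Lars Ahlfors \cite{Ahlfors}.
\begin{enumerate}
\item[(R1)] A Runge set $L$ is $\sO(\Sigma)$-convex and has a basis of compact $\sO(\Sigma)$-convex neighborhoods. Every function holomorphic near $L$ is a uniform limit on $L$ of functions in $\sO(\Sigma)$.
\item[(R2)] Every holomorphic line bundle on $\Sigma$ is trivial. In particular, for each $p\in\Sigma$ some function in $\sO(\Sigma)$ has a simple zero at $p$ and no other zero. Two functions without common zeros generate the unit ideal of $\sO(\Sigma)$.
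\item[(R3)] Every smoothly bounded, relatively compact domain in $\Sigma$ admits a proper holomorphic map onto $D$ with finitely many critical points.
\end{enumerate}

\section{Lifting to a branched cover}\label{lifting}

Throughout this section, $\Sigma$ is a relatively compact domain in an open Riemann surface, $L$ is a connected Runge subset of $\Sigma$, and $\Omega$ is a neighborhood of $L$ in $\Sigma$. We also fix a point $p\in L$, an open neighborhood $U\subset\Sigma$ of $p$, a continuous map $f:\Sigma\to\C^2$, and a number $\vep>0$. We first cover $L$ by thin pieces that all pass through $p$.

\begin{lemma}\label{cover}
There are open sets $V_1,\ldots,V_m$, $m\geq2$, whose closures are Runge in $\Sigma$ and contained in $\Omega$, such that the following hold.
\begin{enumerate}
\item[(i)] The sets $V_j$ cover $L$, each contains $p$, and $V_i\cap V_j$ is connected for all $i$ and $j$.
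\item[(ii)] No $\ol V_j$ contains $U$.
\item[(iii)] For each $j$ there is a map $g_j$, holomorphic near $\ol V_j$, with $|g_j-f|<\vep$ on $\ol V_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a compact $\sO(\Sigma)$-convex neighborhood $L_1\subset\Omega$ of $L$ and a smoothly bounded domain that contains $L$ and has closure in $L_1$. Adjoin to this domain the compact components of its complement. These lie in $L_1$ by the maximum principle. We obtain a smoothly bounded domain $R$, with $L\subset R\subset L_1$, such that $\Sigma\bs R$ has no compact component. Let $h:R\to D$ be as in (R3), and let $Z$ be its set of critical values.

If $S\subset D$ is open, is star-shaped about $0$, and contains $Z$, then $h^{-1}(S)$ is connected. Indeed, every loop in $D\bs Z$ based at a point of $S\bs Z$ can be pushed radially into $S\bs Z$ without crossing $Z$. Since the covering of $D\bs Z$ defined by $h$ is connected, so is its restriction over $S\bs Z$, and this restriction is dense in $h^{-1}(S)$.

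Choose $r<1$ so that $r\ol D$ contains $h(L)\cup Z$. For real $\theta$, let $T_\theta$ be the union of the segments joining $0$ to the points of $Z\cup\{h(p),re^{i\theta}\}$. By Lemma~\ref{fibers}, $\sO(R)$ is dense in $C(h^{-1}(T_\theta))$. Hence there is a holomorphic map $g_\theta:R\to\C^2$ with $|g_\theta-f|<\vep$ on $h^{-1}(T_\theta)$. Let $S_\theta$ be the open $\delta$-neighborhood of $T_\theta$, where $\delta<1-r$ is so small that this inequality persists on $h^{-1}(\ol S_\theta)$ and that $\ol S_\theta$ does not contain the nonempty open set $h(U\cap R)$.

Finitely many of these sets, say $S_1,\ldots,S_m$ with $m\geq2$, cover $r\ol D$. Set $V_j=h^{-1}(S_j)$. Since $h$ is open and proper, $\ol V_j=h^{-1}(\ol S_j)$. Each $S_i\cap S_j$ is star-shaped and contains $Z\cup\{h(p)\}$, so (i) holds. Conditions (ii) and (iii) hold by construction.

Finally, suppose that $O$ is a relatively compact component of $\Sigma\bs\ol V_j$. It cannot meet $\Sigma\bs R$, for it would then contain a closed, noncompact component of that set. Thus $\ol O\subset O\cup\ol V_j\subset R$. The star-shaped compact set $\ol S_j$ is polynomially convex, so the maximum principle gives $h(O)\subset\ol S_j$. Then $O\subset\ol V_j$, which is absurd. Hence $\ol V_j$ is Runge.
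\end{proof}

Next we place the pieces on different sheets of a cover. Let $\pi:\Sigma\times\C\to\Sigma$ be the projection.

\begin{prop}\label{lift}
Let $u:\Sigma\to\C$ be continuous, let $c>0$, and suppose that $\|g-u\|_L>c$ for every function $g$ holomorphic near $L$. Then there is a compact, connected, $\sO(\Sigma\times\C)$-convex set $Y\subset\Omega\times\C$, lying in a one-dimensional complex submanifold of $\Sigma\times\C$, such that the following hold.
\begin{enumerate}
\item[(i)] Some holomorphic map $F:\Sigma\times\C\to\C^2$ satisfies $|F-f\circ\pi|<\vep$ on $Y\bs\pi^{-1}(U)$.
\item[(ii)] $\|G-u\circ\pi\|_Y>c$ for every $G\in\sO(\Sigma\times\C)$.
\end{enumerate}
\end{prop}

\begin{proof}
Shrinking $U$, we may assume that it is connected. Let $V_j$ and $g_j$ be as in Lemma~\ref{cover}. By (R2), there is a function $q$, holomorphic near $\ol\Sigma$, whose only zero is a simple zero at $p$. Write $\Delta_s=\{x\in\Sigma:|q(x)|<s\}$. After multiplying $q$ by a large constant, we may assume that $q$ maps $\Delta_4$ biholomorphically onto $4D$ and that $\Delta_4\subset U\cap V_1\cap\cdots\cap V_m$.

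For a positive integer $N$, set
\[
\Sigma_N=\{(x,t)\in\Sigma\times\C: t^m=q(x)^{mN}-1\},
\]
and let $\pi_N=\pi|\Sigma_N$. The zeros of $q^{mN}-1$ in $\Sigma$ are simple and lie on $\partial\Delta_1$. Thus $\Sigma_N$ is a submanifold, and it has exactly one point over each of these zeros. If $O\subset\Sigma$ is a connected open set containing $\ol\Delta_1$, then each component of $\pi_N^{-1}(O)$ maps onto $O$, so there is only one component. In particular, $\Sigma_N$ is an open Riemann surface. Put $\omega=e^{2\pi i/m}$. Over $\Sigma\bs\ol\Delta_1$, the surface $\Sigma_N$ consists of $m$ disjoint sheets, the images of the maps
\[
s_{N,j}(x)=\Bigl(x,\ \omega^jq(x)^N\bigl(1-q(x)^{-mN}\bigr)^{1/m}\Bigr),\qquad j=1,\ldots,m,
\]
where the principal root is taken. Define
\[
Y_N=\pi_N^{-1}(\ol\Delta_3)\ \cup\ \bigcup_{j=1}^m s_{N,j}(\ol V_j\bs\Delta_3).
\]
Each set in this union is connected and meets the first one, so $Y_N$ is a compact, connected subset of $\Omega\times\C$. We will show that $Y=Y_N$ has the required properties for some $N$.

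Every $G\in\sO(\Sigma_N)$ has the form
\begin{equation}\label{expand}
G(x,t)=\sum_{k=0}^{m-1}a_k(x)t^k,\qquad
a_k(x)t^k=\frac1m\sum_{l=1}^{m}\omega^{-kl}G(x,\omega^lt),
\end{equation}
with $a_k\in\sO(\Sigma)$. (At a point with $t=0$, the function $t$ is a local coordinate, and the $k$th average contains only powers of $t$ congruent to $k$ modulo $m$. So $a_k$ has no pole there.) In particular, $G$ extends holomorphically to $\Sigma\times\C$.

The set $\Sigma_N\bs Y_N$ is the disjoint union of the open sets $s_{N,j}(\Sigma\bs\ol V_j)$, so $Y_N$ is Runge in $\Sigma_N$. Since $\Sigma_N$ is the zero set of a holomorphic function, (R1) and \eqref{expand} show that $Y_N$ is $\sO(\Sigma\times\C)$-convex.

Now consider $E_N=Y_N\bs\pi^{-1}(U)$. The connected set $\pi_N^{-1}(U)$ meets $\Sigma_N\bs Y_N$ by Lemma~\ref{cover}(ii). Hence every component of $\Sigma_N\bs E_N$ contains a component of $\Sigma_N\bs Y_N$, and $E_N$ is also Runge. Moreover, $E_N$ is the disjoint union of the compact sets $s_{N,j}(\ol V_j\bs U)$. The map that equals $g_j\circ\pi$ near the $j$th of these sets is therefore holomorphic near $E_N$. Approximating it by (R1) and extending by \eqref{expand}, we obtain (i) for every $N$.

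Suppose that (ii) fails for every $N$. Then there are functions $G_N\in\sO(\Sigma_N)$ with $|G_N-u\circ\pi|\leq c$ on $Y_N$. They are bounded on $Y_N$ by a constant $M$ independent of $N$. Let $a_{N,k}$ be the coefficients of $G_N$ in \eqref{expand}. Because $Y_N$ contains every point of $\Sigma_N$ over $\ol\Delta_3$, we have
\[
|a_{N,0}-u|\leq c\quad\text{and}\quad |a_{N,k}\,t^k|\leq M\qquad\text{over }\ol\Delta_3.
\]
Now $|t|^m\geq 3^{mN}-1$ over $\partial\Delta_3$, while $|t|^m\leq 2^{mN}+1$ over $\Delta_2$. The maximum principle applied to $a_{N,k}$ gives
\begin{equation}\label{myrberg}
|a_{N,k}\,t^k|\leq M\left(\frac{2^{mN}+1}{3^{mN}-1}\right)^{k/m}\qquad\text{over }\Delta_2.
\end{equation}
For $k\geq1$ the right side tends to $0$ as $N\to\infty$.

By Montel's theorem, there is a subsequence along which $a_{N,0}\to a$ on $\Delta_2$ and, for each $j$, $G_N\circ s_{N,j}\to b_j$ on $V_j\bs\ol\Delta_1$. The limits are holomorphic and differ from $u$ by at most $c$. By \eqref{myrberg}, $b_j=a$ on $\Delta_2\bs\ol\Delta_1$. Thus $b_j$ extends holomorphically to $V_j$, with $b_j=a$ on $\Delta_2$. Since $V_i\cap V_j$ is connected and contains $\Delta_2$, we have $b_i=b_j$ there. The functions $b_j$ therefore define a single function $g$, holomorphic near $L$, with $\|g-u\|_L\leq c$. This contradicts the hypothesis.
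\end{proof}

\section{Proof of Theorem~\ref{main1}}\label{proof1}

For compact $L\subset\C^2$, let $d(L)$ be the distance in $C(L)$ from $\bar z$ to $P(L)$. Let $\kappa(z,w)=(\bar z,\bar w)$.

\begin{definition}
A compact set $L\subset\C^2$ is \emph{admissible} if it is connected and polynomially convex, lies in a one-dimensional complex submanifold of an open subset of $\C^2$, and satisfies $d(L)>1/2$.
\end{definition}

The lift of an admissible set can be placed back in $\C^2$, close to the original set.

\begin{lemma}\label{step}
Let $L$ be admissible, let $W$ be a neighborhood of $L$ in $\C^2$, let $B$ be an open set that meets $L$, and let $\vep>0$. Then there are an admissible set $L'\subset W$ and a polynomial map $Q:\C^2\to\C^2$ such that $|Q-\kappa|<\vep$ on $L'\bs B$.
\end{lemma}

\begin{proof}
Let $\Sigma_0$ be a connected one-dimensional complex submanifold that contains $L$. It is an open Riemann surface. By (R2), it has a zero-free holomorphic tangent field $(v_1,v_2)$, and there is a holomorphic map $\xi=(\xi_1,\xi_2):\Sigma_0\to\C^2$ with $v_1\xi_2-v_2\xi_1=1$. For $\delta>0$, define
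\[
\Phi_\delta:\Sigma_0\times\C\to\C^2,\qquad \Phi_\delta(x,t)=x+\delta t\,\xi(x).
\]
The map $\Phi_1$ is injective on the compact set $L\times\{0\}$ and locally biholomorphic at each of its points. Hence there are a relatively compact domain $\Sigma\subset\Sigma_0$ containing $L$ and a number $\eta>0$ such that $\Phi_1$ maps $\Sigma\times\eta D$ biholomorphically onto an open set $O\subset W$. Then $\Phi_\delta$ maps $\Sigma\times(\eta/\delta)D$ biholomorphically onto $O$. We write $\Phi_\delta^{-1}$ for the inverse of this map. Choose a compact polynomially convex neighborhood $K\subset O$ of $L$ and a number $c$ with $1/2<c<d(L)$.

Since $L$ is polynomially convex, the maximum principle shows that it is Runge in $\Sigma$. If $g$ is holomorphic near $L$ in $\Sigma$, then $g\circ\pi\circ\Phi_1^{-1}$ is holomorphic near $L$ in $\C^2$. Hence $g\in P(L)$, and $\|g-u\|_L>c$ for $u=\bar z$. We can therefore apply Proposition~\ref{lift} with
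\[
\Omega=\Sigma\cap\Int K,\qquad U=\Sigma\cap B,\qquad f=\kappa,\qquad u=\bar z,
\]
with any $p\in L\cap B$, and with $\vep/2$ in place of $\vep$. Let $Y$ and $F$ be the resulting set and map. Choose $\delta$ so small that $Y\subset\Sigma\times(\eta/\delta)D$, that $L'=\Phi_\delta(Y)$ is contained in $K$, and that
\[
\rho=\|\Phi_\delta-\pi\|_Y<\min\{\vep/2,\ c-1/2\}.
\]

The set $L'$ is connected and lies in a one-dimensional submanifold of $O$. For every $G\in\sO(\Sigma\times\C)$, the Oka--Weil theorem gives $G\circ\Phi_\delta^{-1}\in P(K)$. A point $y$ of the polynomial hull of $L'$ lies in $K$ and thus satisfies $|G(\Phi_\delta^{-1}(y))|\leq\|G\|_Y$ for all such $G$. Therefore $y\in L'$, and $L'$ is polynomially convex.

For each polynomial $P$, Proposition~\ref{lift}(ii) applied to $P\circ\Phi_\delta$ gives $\|P-\bar z\|_{L'}>c-\rho$. Hence $d(L')\geq c-\rho>1/2$, and $L'$ is admissible. Finally, $|F\circ\Phi_\delta^{-1}-\kappa|<\vep/2+\rho<\vep$ on $L'\bs B$. We take for $Q$ a sufficiently close polynomial approximation to $F\circ\Phi_\delta^{-1}$ on $K$.
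\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Let $B_1,B_2,\ldots$ be a sequence of open balls in $\C^2$ in which each ball with rational center and radius occurs infinitely often. For a ball $B$, let $B'$ be the concentric closed ball of half the radius. We choose admissible sets $L_n$ and compact polynomially convex sets $K_0\supset K_1\supset\cdots$ with $L_n\subset\Int K_n$.

Begin with $L_0=\ol D\times\{0\}$, for which $d(L_0)=1$, and let $K_0$ be the closed ball of radius $2$ about the origin. Suppose that $L_{n-1}$ and $K_{n-1}$ have been chosen. If $B_n$ misses $L_{n-1}$, set $L_n=L_{n-1}$, and choose $K_n\subset K_{n-1}$ disjoint from $B_n'$. Otherwise, Lemma~\ref{step} gives an admissible set $L_n\subset\Int K_{n-1}$ and a polynomial map $Q_n$ such that $L_n$ lies in the open set $B_n\cup\{|Q_n-\kappa|<1/n\}$. Choose $K_n\subset K_{n-1}$ within this open set, so that
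\begin{equation}\label{approx}
|Q_n-\kappa|<1/n\qquad\text{on }K_n\bs B_n.
\end{equation}

The set $X=\bigcap K_n$ is nonempty, compact, and polynomially convex. If a polynomial $P$ satisfied $|P-\bar z|<1/2$ on $X$, it would do so on some $K_n$ and hence on $L_n$. This is impossible, so $P(X)\neq C(X)$.

Let $E$ be a proper closed subset of $X$. There is a rational ball $B$ disjoint from $E$ such that $B'$ meets $X$. Whenever $B_n=B$, the set $K_n$ meets $B_n'$, so the second alternative occurred and \eqref{approx} holds. Since this happens for infinitely many $n$, both $\bar z$ and $\bar w$ belong to $P(E)$. The Stone--Weierstrass theorem now gives $P(E)=C(E)$.
\end{proof}

\section{A uniform algebra on the suspension of the Cantor set}\label{abstract}

Let $I=[-1,1]$. The \emph{suspension} $J$ of a Cantor set $\sC$ is obtained from $\sC\times I$ by collapsing $\sC\times\{1\}$ and $\sC\times\{-1\}$ to points $p_+$ and $p_-$, which we call the poles. This section is devoted to the following result.

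\begin{theorem}\label{model}
There are a natural uniform algebra $B$ on $J$ and a function $u\in B$ with the following properties.
\begin{enumerate}
\item[(i)] The poles lie in the same Gleason part.
\item[(ii)] $B|E$ is dense in $C(E)$ for each of the two sets $E=\{\pm\operatorname{Re}u\leq1/2\}$.
\item[(iii)] There is an embedding of $J$ in $\R^3$ under which a dense set of functions in $B$ extend to $C^\infty$ functions on $\R^3$.
\end{enumerate}
\end{theorem}

Here the sheets will be joined by contact of high order rather than by branch points, and the order will be raised alternately at the two poles. In this section an \emph{arc} is a continuous injection $\gamma:I\to\C$ with $\gamma(\pm1)=\pm1$. Its image is denoted by $|\gamma|$, and distances between arcs are measured in $C(I)$. The following lemma takes the place of Lemma~\ref{cover}.

\begin{lemma}\label{sweep}
Let $\gamma$ be an arc, and let $\vep>0$. There are a domain $W$, containing $|\gamma|$ and contained in its $\vep$-neighborhood, and a compact set $\sF$ of arcs, containing $\gamma$ and contained in the open $\vep$-ball about $\gamma$, with the following property.

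Suppose that for each $\beta\in\sF$, the function $g_\beta$ is holomorphic near $|\beta|$ and bounded by $1$ on $|\beta|$. Suppose also that for some $e\in\{-1,1\}$ all the $g_\beta$ have the same germ at $e$. Then there is a function $g\in\sO(W)$, bounded by $1$, that agrees with $g_\gamma$ near $|\gamma|$.
\end{lemma}

\begin{proof}
By the Schoenflies theorem, $\gamma$ extends to a homeomorphism of the plane. We use this homeomorphism as a topological chart in which to describe sets and arcs, so that $\gamma$ becomes the inclusion of $I$. Holomorphy still refers to the original complex structure.

Let $0<r<1/4$, and let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,r]$, and equal to $0$ on $[2r,\infty)$. Let $\sF$ consist of the arcs
\begin{align*}
\beta_s(x)&=x+is(1-x^2), && |s|\leq r,\\
\alpha_\theta(x)&=\pm1+(x\mp1)\exp\bigl(i\theta\chi(|x\mp1|)\bigr)\quad\text{for }\pm x\geq0, && |\theta|\leq\pi.
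\end{align*}
Let $W$ be the union of the lens $\Lambda=\{x+iy:|y|<r(1-x^2)\}$ and the open discs $D_\pm$ of radius $r$ about $\pm1$. For small $r$, the conditions involving $\vep$ hold.

By uniqueness of analytic continuation, $g_{\beta'}=g_\beta$ near $|\beta'|$ whenever $\beta'\in\sF$ is sufficiently close to $\beta$. Since $\sF$ is connected, the $g_\beta$ have a common germ at $-e$ as well. Each point of $\Lambda$ lies on exactly one arc $\beta_s$, and assigning to it the value of $g_{\beta_s}$ defines a holomorphic function on $\Lambda$. Similarly, each radius of $D_\pm$ is an end segment of some $\alpha_\theta$, along which $g_{\alpha_\theta}$ continues the common germ at the center. These continuations define a holomorphic function on $D_\pm$.

The three functions so obtained are bounded by $1$ and agree with $g_\gamma$ near the points of $I$ in their domains. Each of the sets $\Lambda\cap D_\pm$ is connected and meets $I$, so the three functions define a single function on $W$.
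\end{proof}

We now choose integers $m_n\geq2$ and $N_n\geq1$ inductively. Set $e_n=(-1)^n$, and define polynomials
\[
q_0(z)=z^2-1,\qquad q_n(z)=q_{n-1}(z)(z-e_n)^{N_n}.
\]
A \emph{word of length $n$} is an element of $\prod_{k=1}^n\{1,\ldots,m_k\}$. To each word $\sigma$ we will attach an arc $\gamma_\sigma$, a number $\vep_\sigma>0$, and corresponding sets $W_\sigma$ and $\sF_\sigma$ from Lemma~\ref{sweep}.

\begin{definition}
A \emph{compatible family of level $n$} consists of functions $g_\sigma\in\sO(W_\sigma)$, indexed by the words of length $n$, with the following property. For $1\leq k\leq n$, the difference $g_\sigma-g_{\sigma'}$ is divisible by $q_k$ near $\pm1$ whenever $\sigma$ and $\sigma'$ agree in their first $k-1$ places.
\end{definition}

The members of such a family have common values $g(1)$ and $g(-1)$. For a fixed $c<2$, we will arrange that
\begin{equation}\label{invariant}
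|g(1)-g(-1)|<c\quad\text{for every compatible family bounded by $1$.}
\end{equation}
For the empty word, take the inclusion of $I$ as the arc and $1$ as the number. Montel's theorem and the maximum principle give a constant $c<2$ for which \eqref{invariant} holds at level $0$.

Suppose that the choices have been made through level $n-1$. Let $l_n$ be the order of the zero of $q_{n-1}$ at $-e_n$. Fix a word $\sigma$ of length $n-1$ and an arc $\beta\in\sF_\sigma$. On $|\beta|$, the function $\bar z+e_n$ is a uniform limit of continuous functions that vanish near $-e_n$, and each of these is a continuous multiple of $(z+e_n)^{l_n}$. By Lavrentiev's theorem, there is therefore a polynomial $h_\beta$ such that
\begin{equation}\label{barz}
\bigl|(z+e_n)^{l_n}h_\beta(z)-e_n-\bar z\bigr|<1/n
\end{equation}
on $|\beta|$. Choose $0<\vep_\beta<1/n$ so small that
\begin{enumerate}
\item[(a)] inequality \eqref{barz} holds on the closed $\vep_\beta$-neighborhood of $|\beta|$;
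\item[(b)] $\|\beta-\gamma_\sigma\|_I+\vep_\beta<\vep_\sigma$;
\item[(c)] $|\beta(x)-\beta(y)|>2\vep_\beta$ whenever $|x-y|\geq1/n$.
\end{enumerate}
Apply Lemma~\ref{sweep} to $\beta$ and $\vep_\beta$ to obtain $W_\beta$ and $\sF_\beta$.

Since $\sF_\sigma$ is compact, we can select finitely many of its members, $\gamma_{\sigma1},\ldots,\gamma_{\sigma m_n}$, so that every arc in $\sF_\sigma$ has its image in one of the corresponding domains $W_\beta$. We take $\gamma_{\sigma1}=\gamma_\sigma$. By allowing repetitions, we make $m_n\geq2$ independent of $\sigma$. Attach to the word $\sigma j$ the data just chosen for $\beta=\gamma_{\sigma j}$, including the polynomial $h_{\sigma j}$.

We claim that \eqref{invariant} holds at level $n$ for some choice of $N_n$. If not, let $N_n\to\infty$ and apply Montel's theorem. We obtain functions $g_{\sigma j}\in\sO(W_{\sigma j})$, bounded by $1$, that satisfy the divisibility conditions for $k\leq n-1$ and have common values at $\pm1$ with $|g(1)-g(-1)|\geq c$. In addition, for each $\sigma$ the functions $g_{\sigma1},\ldots,g_{\sigma m_n}$ have the same germ at $e_n$. Lemma~\ref{sweep} now gives $g_\sigma\in\sO(W_\sigma)$, bounded by $1$, with the same germs at $\pm1$ as $g_{\sigma1}$. The family $(g_\sigma)$ violates \eqref{invariant} at level $n-1$. This proves the claim and completes the induction.

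\begin{proof}[Proof of Theorem~\ref{model}]
Take $\sC=\prod_{n=1}^\infty\{1,\ldots,m_n\}$. For $\tau\in\sC$, let $\tau|n$ be its initial word of length $n$. By (b), the arcs $\gamma_{\tau|n}$ converge to a map $\gamma_\tau$ that depends continuously on $\tau$ and satisfies
\begin{equation}\label{near}
\|\gamma_\tau-\gamma_{\tau|n}\|_I\leq\vep_{\tau|n}<1/n.
\end{equation}
By (c), $\gamma_\tau$ is an arc. Thus $u(\tau,x)=\gamma_\tau(x)$ defines a continuous function on $J$ that takes the values $\pm1$ only at the poles.

Let $\sA_n$ consist of the functions $g(\tau,x)=g_{\tau|n}(u(\tau,x))$, where $(g_\sigma)$ is a compatible family of \emph{polynomials} of level $n$. The $\sA_n$ form an increasing sequence of subalgebras of $C(J)$ that contain $1$ and $u$. Let $B$ be the closure of their union. For a word $\sigma$ of length $n$, the algebra $\sA_n$ contains the function $b_\sigma$ that equals $q_n(u)$ where $\tau|n=\sigma$ and vanishes elsewhere. The functions $u$ and $b_\sigma$ separate points, so $B$ is a uniform algebra.

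To prove that $B$ is natural, let $\phi$ be a multiplicative linear functional on $B$, and set $\lambda=\phi(u)$. First suppose that $\lambda=\pm1$, and let $g\in\sA_n$ vanish at the corresponding pole. For large $k$, each polynomial $(z+\lambda)^kg_\sigma^k$ is divisible by $(z-\lambda)q_n$. Hence $(u+\lambda)^kg^k\in(u-\lambda)\sA_n$, and $\phi(g)=0$. So $\phi$ is evaluation at that pole.

Now suppose that $\lambda\neq\pm1$. The functions $b_\sigma$ with $\sigma$ of length $n$ have sum $q_n(u)$, and $b_\sigma b_{\sigma'}=0$ unless one of the two words extends the other. It follows that there is a point $\tau\in\sC$ with $\phi(b_{\tau|n})=q_n(\lambda)\neq0$ for all $n$. For $g\in\sA_n$ we have $gb_{\tau|n}=g_{\tau|n}(u)b_{\tau|n}$, and so $\phi(g)=g_{\tau|n}(\lambda)$. It remains to see that $\lambda\in|\gamma_\tau|$. Otherwise there is a polynomial $P$ with $P(\lambda)=1$ and $|P|<1/2$ on $|\gamma_\tau|$. For large $n$ we have $|P(u)|<1/2$ on the support of $b_{\tau|n}$. Then $P(u)^kb_{\tau|n}\to0$ uniformly as $k\to\infty$, whereas $\phi$ has the value $q_n(\lambda)$ on each of these functions. This contradiction shows that $B$ is natural.

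For (i), let $g\in\sA_k$ satisfy $\|g\|_J<1$. By \eqref{near}, $W_{\tau|n}$ lies within distance $2/n$ of $|\gamma_\tau|$. Only finitely many polynomials occur in the definition of $g$. So for large $n$, the function $g$, regarded as a compatible family of level $n$, is bounded by $1$. Then \eqref{invariant} gives $|g(p_+)-g(p_-)|<c$, and (i) follows.

For (ii), let $E=\{e\operatorname{Re}u\leq1/2\}$ with $e=\pm1$, and let $B_E$ be the closure of $B|E$. The set $u(E)$ lies in a closed half-plane that omits $e$, so $1/(u-e)\in B_E$. Whenever $e_n=e$, we have $q_n(z)=(z+e)^{l_n}(z-e)^{k_n}$ for some $k_n$. The function
\[
-e+(u-e)^{-k_n}\sum_{\sigma}h_\sigma(u)\,b_\sigma,
\]
where the sum is over the words of length $n$, belongs to $B_E$. By (a) and \eqref{near}, it differs from $\bar u$ by less than $1/n$. Hence $\bar u\in B_E$, and each set of antisymmetry for $B_E$ lies in a fiber $\{u=\lambda\}$. For $\lambda=\pm1$ this fiber is a point. For other $\lambda$, the functions $b_\sigma/q_n(\lambda)$, with $n$ the length of $\sigma$, are real on the fiber and separate its points. Bishop's decomposition gives $B_E=C(E)$.

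For (iii), identify $\sC$ with a subset of $[0,1]$. Let $\Psi$ be a homeomorphism of the plane of class $C^\infty$ such that $\Psi\mp1$ vanishes to infinite order at $\pm1$. (A radial modification of the identity near these two points will do.) With $\zeta=\Psi^{-1}\circ u$, the map
\[
(\tau,x)\longmapsto\bigl(\zeta,\ \tau\,|\zeta^2-1|^2\bigr)
\]
embeds $J$ in $\C\times\R$. Let $g\in\sA_n$, and fix a word $\sigma_0$ of length $n$. For each word $\sigma$ of length $n$, choose a compactly supported $\psi_\sigma\in C^\infty(\R)$ whose restriction to $\sC$ is the characteristic function of $\{\tau:\tau|n=\sigma\}$. Then $g$ is the restriction of
\[
(\zeta,s)\longmapsto g_{\sigma_0}(\Psi(\zeta))+\sum_\sigma(g_\sigma-g_{\sigma_0})(\Psi(\zeta))\;\psi_\sigma\!\left(\frac{s}{|\zeta^2-1|^2}\right),
\]
where the sum is taken to be $0$ when $\zeta=\pm1$. In each summand, the first factor vanishes to infinite order at $\zeta=\pm1$, while every derivative of the second grows at most like a power of $1/|\zeta^2-1|$. So this extension is of class $C^\infty$.
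\end{proof}

\section{Proofs of Theorems~\ref{main2} and~\ref{main3}}\label{proof23}

We transplant the two model algebras by the construction used in the proof of \cite[Theorem~4.4]{Izzo}.

\begin{lemma}\label{transplant}
Let $B$ be a natural uniform algebra on a closed subset $Z$ of a compact Hausdorff space $K$, and let $A=\{f\in C(K):f|Z\in B\}$. Then $A$ is a natural uniform algebra on $K$, and $A|Z=B$. If $E\subset K$ is closed and $B|(E\cap Z)$ is dense in $C(E\cap Z)$, then $A|E$ is dense in $C(E)$.
\end{lemma}

\begin{proof}
The Tietze extension theorem shows that $A$ separates points and that $A|Z=B$. The kernel of the restriction to $Z$ is the ideal $C_0(K\bs Z)$. A multiplicative linear functional that annihilates this ideal comes from $B$, and so it is evaluation at a point of $Z$. Any other one agrees on the ideal, and therefore on $A$, with evaluation at a point of $K\bs Z$. For the last assertion, a measure on $E$ that annihilates $A$ is carried by $E\cap Z$ and annihilates $B$, so it is zero.
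\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Apply Lemma~\ref{transplant} with $Z=J$ and with the algebra $B$ of Theorem~\ref{model}. Extend $u$ continuously to $K$. Then $A|E$ is dense in $C(E)$ for each of the sets $E=\{\pm\operatorname{Re}u\leq1/2\}$, and the interiors of these sets cover $K$. The poles of $J$ lie in the same Gleason part for $B$, and hence for $A$. In particular, $A\neq C(K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
With $\sC\subset[0,1]$, the map $(\tau,x)\mapsto(x,\tau(1-x^2))$ embeds $J$ in the plane. So the first assertion is a case of Theorem~\ref{main2}.

If $m\geq3$, place $J$ in a coordinate chart of $M$ by means of Theorem~\ref{model}(iii), and define $A$ as in the preceding proof. Given $f\in A$ and $\vep>0$, there is a function $g\in A\cap C^\infty(M)$ with $\|f-g\|_J<\vep$. The difference $f-g$ is within $2\vep$ on $M$ of a smooth function that vanishes near $J$, and such a function belongs to $A$. Thus $A\cap C^\infty(M)$ is dense in $A$.

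If $m\geq4$, identify a chart of $M$ with $\C^2\times\R^{m-4}$, and place the set $X$ of Theorem~\ref{main1} in $\C^2\times\{0\}$. Apply Lemma~\ref{transplant} with $Z=X$ and $B=P(X)$. Every point of $M$ has a closed neighborhood that does not contain $X$, so $A$ is locally dense. It is also natural and different from $C(M)$.

Let $z,w,x_1,\ldots,x_{m-4}$ be smooth functions on $M$ that agree near $X$ with the coordinates of the chart. Let $\rho$ be a smooth real function with zero set $X$, and let $(y_1,\ldots,y_k)$ be a smooth embedding of $M$ in $\R^k$. As in \cite[Lemma~3.8]{ISW} and \cite[Section~5]{Izzo}, consider the map
\[
(z,w,x_1,\ldots,x_{m-4},\rho,\rho y_1,\ldots,\rho y_k).
\]
It is an injective immersion, and its components belong to $A$. Each set of antisymmetry for the uniform algebra they generate is a point or a subset of $X$, and the restriction of that algebra to $X$ is dense in $P(X)$. By Bishop's decomposition, the components generate $A$. Since $A$ is natural, the embedded manifold is polynomially convex.
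\end{proof}

\section{Maximal subalgebras and open questions}\label{conclusion}

The poles in Theorem~\ref{model} are not peak points for $B$, although each has a closed neighborhood on which $B$ is dense in the continuous functions. Thus in Hugo Rossi's local peak point theorem \cite{Rossi}, it is not enough for the locally peaking function to be a local uniform limit of members of the algebra.

Hoffman and Singer showed that a nontrivial pervasive algebra is antisymmetric and that none of its nonzero members vanishes on a nonempty open set. The algebra $P(X)$ of Theorem~\ref{main1} therefore has these properties. They also showed that a maximal subalgebra is pervasive on its essential set (see \cite{HS} and \cite[Section~2]{GO}). An affirmative answer to Question~\ref{tulane} would consequently have given a negative answer to the following question from the same symposium \cite[p.~348, Question~23]{Birtel}, which is recalled in \cite{Izzo-Dir}.

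\begin{question}
Is there a maximal subalgebra of some $C(X)$ whose maximal ideal space coincides with its Shilov boundary?
\end{question}

Theorem~\ref{main1} shows that pervasiveness is no obstruction. It does not answer the question, for we do not know whether our algebra is contained in a maximal one.

On three-manifolds, our proof of Theorem~\ref{main3} uses infinitely many smooth generators. In view of \cite{Izzo-loc}, this leaves one case of the embedding assertion in that theorem undecided.

\begin{question}
Is there a smooth, compact, polynomially convex three-manifold $M$ in some $\C^N$ such that $P(M)$ is locally dense but different from $C(M)$?
\end{question}

\begin{thebibliography}{99}

\bibitem{Ahlfors} L.~V. Ahlfors, \emph{Open Riemann surfaces and extremal problems on compact subregions}, Comment. Math. Helv. \textbf{24} (1950), 100--134.

\bibitem{AI} J.~T. Anderson and A.~J. Izzo, \emph{Localization for uniform algebras generated by real-analytic functions}, arXiv:1509.08041.

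\bibitem{Birtel} F.~T. Birtel (ed.), \emph{Function Algebras} (Proc. Internat. Sympos., Tulane Univ., 1965), Scott, Foresman, 1966.

\bibitem{Cole} B.~J. Cole, \emph{One-point parts and the peak point conjecture}, Ph.D. thesis, Yale University, 1968.

\bibitem{Forster} O. Forster, \emph{Lectures on Riemann Surfaces}, Springer, 1981.

\bibitem{Gamelin} T.~W. Gamelin, \emph{Uniform Algebras}, 2nd ed., Chelsea, 1984.

\bibitem{Gamelin2} T.~W. Gamelin, \emph{Uniform Algebras and Jensen Measures}, Cambridge Univ. Press, 1978.

\bibitem{GO} P. Gorkin and A.~G. O'Farrell, \emph{Pervasive algebras and maximal subalgebras}, Studia Math. \textbf{206} (2011), 1--24.

\bibitem{HS} K. Hoffman and I.~M. Singer, \emph{Maximal algebras of continuous functions}, Acta Math. \textbf{103} (1960), 217--241.

\bibitem{Izzo-loc} A.~J. Izzo, \emph{Localization for uniform algebras generated by smooth functions on two-manifolds}, Bull. London Math. Soc. \textbf{42} (2010).

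\bibitem{Izzo} A.~J. Izzo, \emph{No topological condition implies equality of polynomial and rational hulls}, arXiv preprint, June 2018.

\bibitem{Izzo-union} A.~J. Izzo, \emph{Polynomially convex sets whose union has nontrivial hull}, arXiv:2108.08901.

\bibitem{Izzo-Dir} A.~J. Izzo, \emph{A nontrivial uniform algebra Dirichlet on its maximal ideal space}, arXiv:2403.19583.

\bibitem{IL} A.~J. Izzo and N. Levenberg, \emph{A Cantor set whose polynomial hull contains no analytic discs}, Ark. Mat. \textbf{57} (2019).

\bibitem{ISW} A.~J. Izzo, H. Samuelsson Kalm, and E.~F. Wold, \emph{Presence or absence of analytic structure in maximal ideal spaces}, Math. Ann. \textbf{366} (2016).

\bibitem{Kallin} E. Kallin, \emph{A nonlocal function algebra}, Proc. Nat. Acad. Sci. U.S.A. \textbf{49} (1963), 821--824.

\bibitem{Myrberg} P.~J. Myrberg, \emph{\"Uber die analytische Fortsetzung von beschr\"ankten Funktionen}, Ann. Acad. Sci. Fenn. Ser. A I, no.~58 (1949).

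\bibitem{Rainwater} J. Rainwater, \emph{A remark on regular Banach algebras}, Proc. Amer. Math. Soc. \textbf{18} (1967), 255--256.

\bibitem{Rossi} H. Rossi, \emph{The local maximum modulus principle}, Ann. of Math. \textbf{72} (1960), 1--11.

\bibitem{Stout} E.~L. Stout, \emph{Polynomial Convexity}, Birkh\"auser, 2007.

\bibitem{Wermer} J. Wermer, \emph{Polynomially convex hulls and analyticity}, Ark. Mat. \textbf{20} (1982), 129--135.

\end{thebibliography}

\end{document}
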